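\documentclass[letterpaper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{asm}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title{Phase Separation for Random Walks with Exclusion\\ in a Common Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nearest-neighbor random walks on $\Z$ which move in a common random
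environment and interact by exclusion. When the probabilities of a step to the
right are i.i.d., nonconstant and uniformly larger than $1/2$, we prove that
the flux is concave and equals its maximum on a whole interval of densities.
No stationary distribution has a density inside this plateau, and a system
started at such a density separates into two phases. We also obtain the plateau
for i.i.d.\ bond and site disorder of any strength. The plateau was predicted by
Tripathy and Barma, and earlier proofs were confined to totally asymmetric
jumps, where last passage percolation is available. Our main tool is a lower
bound on the current, valid in a fixed environment, in terms of an invariant
measure of a single walk. It also leads to a necessary and sufficient condition,
for an arbitrary environment, for the existence of a stationary distribution
with positive current.
\end{abstract}

\section{Introduction and Statement of the Main Results}

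This paper concerns particles on $\Z$ which perform random walks in one and the
same environment, subject to the rule that no two may occupy the same site.
Fix $c>0$ and let $\Omega:=([c,1]\times[0,1])^\Z$. An environment
$\w=(p_x,q_x)_{x\in\Z}\in\Omega$ assigns two rates to the bond $x$, which joins
the sites $x$ and $x+1$. A particle jumps from $x$ to $x+1$ at rate $p_x$ and
from $x+1$ to $x$ at rate $q_x$, and jumps onto occupied sites are suppressed.
The configuration at time $t$ is $\eta_t\in\{0,1\}^\Z$. We write $E_{\w,\pi}$
for the \emph{quenched} expectation when $\eta_0$ has law $\pi$. When $\w$ is
random with law $P$, we write $\P$ and $\E$ for the \emph{averaged} probability
and expectation. The instantaneous current across the bond $x$ is
\[
 j_x(\w,\eta):=p_x\,\eta(x)(1-\eta(x+1))-q_x\,\eta(x+1)(1-\eta(x)).
\]
If $\pi$ is stationary in the environment $\w$, then $\int j_x\,d\pi$ does not
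depend on $x$, and we call it the current of $\pi$.

Let $\theta^x$ denote the shifts, and define
\begin{equation}\label{fdef}
 f(\w):=\sum_{n\ge0}\frac1{p_n}\prod_{i=0}^{n-1}\frac{q_i}{p_i}\in[1,\infty],
 \qquad f_x:=f(\theta^x\w).
\end{equation}
When the $f_x$ are finite they form an invariant measure for a single walk, with
\begin{equation}\label{frec}
 p_xf_x-q_xf_{x+1}=1 .
\end{equation}
Without exclusion, this function describes the whole system. Independent
Poisson$(\alpha f_x)$ occupation numbers are stationary \cite{CL}. For
ballistic walks in an i.i.d.\ environment, Peterson \cite{Pet} showed that these
distributions attract a natural class of initial laws, that there is one for
every density, and that the hydrodynamic flux is $v\rho$ with $v:=1/E_P[f]$.
We ask what becomes of these statements when the walks interact.

\begin{asm}\label{ergasm}
The law $P$ is stationary and ergodic under the shifts.
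\end{asm}

Let $\cS$ be the set of shift-invariant laws of $(\w,\eta)$ whose first marginal
is $P$. Let $\cS_\rho$ consist of those under which $\eta$ has empirical density
$\rho$ almost surely. It contains, for example, the initial laws of density
$\rho$ used in \cite{Pet}, which are product measures given $\w$. If
$(\w,\eta_0)$ has law $\mu$, we denote the law of $(\w,\eta_t)$ by $\mu_t$. We
call $\mu$ stationary if $\mu_t=\mu$ for all $t$.

\begin{prop}\label{equilibria}
Let Assumption \ref{ergasm} hold. There is a closed set $\cR\subset[0,1]$,
containing $0$ and $1$, such that $\cS_\rho$ contains exactly one stationary law
$\nu_\rho$ if $\rho\in\cR$, and none otherwise. Every stationary law in $\cS$ is
a mixture of the $\nu_\rho$. Let $\mu\in\cS_\rho$. If $\rho\in\cR$, then
$\mu_t\to\nu_\rho$ weakly. If $\rho\notin\cR$ and $\rho_1<\rho<\rho_2$ are its
nearest neighbors in $\cR$, then
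\begin{equation}\label{mixture}
 \mu_t\longrightarrow\frac{\rho_2-\rho}{\rho_2-\rho_1}\,\nu_{\rho_1}
 +\frac{\rho-\rho_1}{\rho_2-\rho_1}\,\nu_{\rho_2}.
\end{equation}
\end{prop}

This proposition is essentially known, and we prove it only for completeness.
The laws $\nu_\rho$ were constructed by Bahadoran, Guiol, Ravishankar and Saada
\cite{BGRS}, and the convergence follows from couplings like those of
\cite{BM,Pet}. It allows us to define the \emph{flux}
\[
 J(\rho):=\lim_{t\to\infty}\int j_0\,d\mu_t,\qquad \mu\in\cS_\rho .
\]
Thus $J(\rho)$ is the current of $\nu_\rho$ for $\rho\in\cR$, and $J$ is affine
across each gap of $\cR$. This is the function that governs the hydrodynamic
limits of \cite{Sep,BGRS}. The laws $\nu_\rho$ are not explicit, and the
difficulty is to say anything about $\cR$ or $J$. Our main result requires that
the environment contain long stretches which are as slow as possible.

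\begin{asm}\label{slowasm}
There is a $d>0$ such that $f\le1/d$, $P$-a.s., and
$P(p_x-q_x\le d+\e\text{ for }0\le x\le n)>0$ for all $n\ge1$ and $\e>0$.
\end{asm}

This holds in the three standard models.
\begin{itemize}
\item[(A)] \emph{Random walks in random environment} \cite{CL,Pet}. Here
 $p_x=w_x$ and $q_x=1-w_{x+1}$, where the $w_x$ are i.i.d.\ and
 $d:=2\essinf w_0-1>0$.
\item[(B)] \emph{Bond disorder} \cite{TB}. The pairs $(p_x,q_x)$ are i.i.d.\ and
 $d:=\essinf(p_0-q_0)>0$.
\item[(C)] \emph{Site disorder} \cite{BGRS}. Here $p_x=ps_x$ and $q_x=qs_{x+1}$,
 where $0\le q<p$, the $s_x$ are i.i.d., and $d:=(p-q)\essinf s_0>0$.
\end{itemize}
In (A) and (B) we have $p_x-q_x\ge d$. By induction on the partial sums in
\eqref{fdef}, this gives $f\le1/d$, and then $f_x<1/d$ whenever $p_x-q_x>d$. In
(C) we have $f=1/((p-q)s_0)$. Hence in all three models the condition
\begin{equation}\label{nondeg}
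 P(f_0<1/d\text{ and }f_1<1/d)>0
\end{equation}
holds unless the drift $p_0-q_0$ is constant. If the drift is constant, then
$J(\rho)=d\rho(1-\rho)$ by \eqref{bernoulli} below.

\begin{thm}\label{plateau}
Let Assumptions \ref{ergasm} and \ref{slowasm} hold, and let
$\rho_*:=E_P\big[\frac{d\,f}{1+d\,f}\big]$. Then
\[
 \max_{\rho}J(\rho)=J(\rho_*)=\frac d4 .
\]
If \eqref{nondeg} holds, then $J=d/4$ on $[\rho_*,\rho^*]$ for some
$\rho^*>\rho_*$.
\end{thm}

So in each of the models (A)--(C), the flux has a plateau if and only if the
drift is not constant.

A plateau was predicted by Tripathy and Barma \cite{TB}; see also \cite{Krug}.
For totally asymmetric jumps ($q_x\equiv0$), Bahadoran and Bodineau \cite{BB}
proved it for dilute disorder under an additional hypothesis, and Sly \cite{Sly}
proved it for all i.i.d.\ rates bounded away from zero. Both proofs use the last
passage representation of \cite{Sep}, which is lost as soon as backward jumps are
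allowed. Bahadoran and Bodineau suggested that the plateau should persist in
models without that representation, and left this open. Theorem \ref{plateau}
settles the question for partially asymmetric exclusion.

The lower bound in Theorem \ref{plateau} comes from the following estimate, in
which the environment is fixed. Let $\pi^\w_\alpha$ be the product measure under
which the site $x$ is occupied with probability $\alpha f_x/(1+\alpha f_x)$.
This is the exclusion counterpart of the Poisson measures above. It is not
stationary in general, but its current can be bounded at all times.

\begin{prop}\label{key}
Let $\w\in\Omega$ and $d>0$ satisfy $f_x\le1/d$ for all $x$. Then for all
$\alpha\in(0,d]$ and $t\ge0$,
\[
 E_{\w,\pi^\w_\alpha}\big[j_0(\w,\eta_t)\big]\ge\frac{\alpha}{(1+\alpha/d)^2}.
\]
\end{prop}

We turn next to the stationary distributions. Here we need every bond to favor
the same direction.

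\begin{asm}\label{driftasm}
$\essinf(p_0-q_0)>0$.
\end{asm}

\begin{thm}\label{concave}
Let Assumptions \ref{ergasm} and \ref{driftasm} hold. Then $J$ is concave and
$J'(0+)=v$. A density $\rho\in(0,1)$ belongs to $\cR$ if and only if $J$ is not
affine on any neighborhood of $\rho$.
\end{thm}

Concavity was obtained in \cite{Sep} for totally asymmetric jumps, again from the
last passage representation. Together, the two theorems show that the convergence
theorem of \cite{Pet} fails for interacting walks on an interval of densities.

\begin{cor}\label{separation}
Let Assumptions \ref{ergasm}--\ref{driftasm} and \eqref{nondeg} hold. Then
$\{J=d/4\}=[\rho_-,\rho_+]$, where
\[
 \frac d{4v}\le\rho_-\le\rho_*<\rho_+<1 .
\]
There are stationary laws $\nu_{\rho_-}$ and $\nu_{\rho_+}$. If
$\rho\in(\rho_-,\rho_+)$, then $\cS_\rho$ contains no stationary law, and for
every $\mu\in\cS_\rho$,
\[
 \mu_t\longrightarrow\frac{\rho_+-\rho}{\rho_+-\rho_-}\,\nu_{\rho_-}
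 +\frac{\rho-\rho_-}{\rho_+-\rho_-}\,\nu_{\rho_+}.
\]
If $p_0-q_0\ge d$ almost surely, as in (A) and (B), then $\rho_-<1/2<\rho_+$.
\end{cor}

In other words, at a late time a large fixed window has density close to
$\rho_-$ or to $\rho_+$, and not close to the initial density $\rho$.

\begin{rem}
When $q_x\equiv0$, put $u:=d/p_0$. Our proof gives a plateau centered at $1/2$
with half-width at least $\frac12E_P[\frac{1-u}{1+u}]$. This improves the bound
$\frac14E_P[1-u]$ of \cite{Sly}.
\end{rem}

\begin{rem}
We do not prove that the plateau is the only affine piece of $J$. By Theorem
\ref{concave}, this is equivalent to every density outside $(\rho_-,\rho_+)$
belonging to $\cR$. Also, in model (C) with strong disorder Assumption
\ref{driftasm} fails. Theorem \ref{plateau} still applies there, but we do not
claim concavity.
\end{rem}

Finally, Chayes and Liggett \cite{CL} gave conditions for the existence and for
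the nonexistence of nonreversible stationary distributions, which match when the
environment is i.i.d. Proposition \ref{key} leads to a criterion for a positive
current in every environment.

\begin{thm}\label{criterion}
Let $\w\in\Omega$. There is a stationary distribution with positive current if
and only if $\sup_xf_x<\infty$. In that case there is one with current at least
$1/(4\sup_xf_x)$.
\end{thm}

Section \ref{sec:bound} contains the proof of Proposition \ref{key} and of a
perturbed version of it. In Section \ref{sec:plateau} we use these bounds to
prove Theorems \ref{plateau} and \ref{criterion}. Section \ref{sec:stat} treats
the stationary distributions. Its first part, which proves Proposition
\ref{equilibria}, does not depend on Section \ref{sec:plateau}.

\section{Quenched Lower Bounds on the Current}\label{sec:bound}

Throughout this section $\w$ and $t$ are fixed. We construct the process from
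independent Poisson clocks, a right clock of rate $p_x$ and a left clock of rate
$q_x$ at each bond $x$. The \emph{basic coupling} runs several configurations
with the same clocks. A \emph{height function} for the process satisfies
$h_t(x-1)-h_t(x)=\eta_t(x)$, with $h_t(x)-h_0(x)$ equal to the net number of
jumps across the bond $x$ by time $t$.

We will write the mean current as an integral of nonnegative functions $D_x$
against signed measures $N_x$. We then find probability measures $T_x$ against
which the same functions have total integral one. The proposition is thereby
reduced to a comparison of $N_x$ with $T_x$, which no longer involves the
dynamics.

Let
\[
 \phi(\eta):=E_{\w,\delta_\eta}[h_t(0)-h_0(0)]
 =\int_0^tE_{\w,\delta_\eta}[j_0(\w,\eta_s)]\,ds .
\]
The rates are bounded and $j_0$ is local. Therefore, by \cite[Theorem
I.3.9]{Lig}, the oscillations of $\phi$ in the individual coordinates are
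summable, $\phi$ is in the domain of the generator $L$, and
\begin{equation}\label{gen}
 E_{\w,\delta_\eta}[j_0(\w,\eta_t)]=j_0(\w,\eta)+L\phi(\eta).
\end{equation}
If $\xi$ is a configuration on $\Z\setminus\{x,x+1\}$, let $(\xi,10)$ and
$(\xi,01)$ be its extensions with the indicated values at $x$ and $x+1$. For an
initial law $\pi$, define
\begin{align*}
 D_x(\xi)&:=\phi(\xi,01)-\phi(\xi,10)+\ind{x=0},\\
 N_x(d\xi)&:=p_x\,\pi(d\xi,10)-q_x\,\pi(d\xi,01).
\end{align*}

\begin{lem}\label{Dlem}
We have $D_x\ge0$ and
$E_{\w,\pi}[j_0(\w,\eta_t)]=\sum_x\int D_x\,dN_x$.
\end{lem}

\begin{proof}
The identity is \eqref{gen} integrated against $\pi$. A ring of the right clock
at $x$ replaces $h(x)$ by $\min\{h(x-1),h(x+1)+1\}$. A ring of the left clock
replaces it by $\max\{h(x-1)-1,h(x+1)\}$. Both maps are monotone, so the basic
coupling preserves the order of height functions. If $h$ is a height function of
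$(\xi,10)$, then $h+\mathbf 1_{\{x\}}$ is one of $(\xi,01)$. The expected
difference of their evolutions at the bond $0$ and time $t$ is $D_x(\xi)$, which
is therefore nonnegative.
\end{proof}

Our initial laws will all have the following form. Each site first receives a
random \emph{type}, which is \emph{free}, \emph{vacant} or \emph{packed}. Vacant
sites are empty and packed sites are occupied. Given the types, the free sites
are occupied independently with a common probability $\beta\in(0,1)$. We require
that there be infinitely many free sites in both directions, and that every
maximal run of packed sites have length two.

Let $a<b$ be consecutive free sites. Start from $\eta$, with the values at $a$
and $b$ reset to $1$ and $0$. We \emph{transfer} a particle from $a$ to $b$ by
right jumps, as follows. The particle steps through vacant sites one at a time.
When it reaches $y-1$ and $\{y,y+1\}$ is a packed pair, the sites $y-1,\dots,y+2$
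go through the states
\begin{equation}\label{pass}
 1110\to1101\to1011\to0111,
\end{equation}
and the transfer continues with the particle at $y+2$. At the end, the
configuration is $\eta$ with the values at $a$ and $b$ reset to $0$ and $1$. Each
bond $x\in[a,b)$ has been crossed exactly once. Let $\xi_x$ be the configuration
off $\{x,x+1\}$ at the moment of that crossing, and let $T_x$ be the law of
$\xi_x$. This defines $T_x$ for every $x\in\Z$.

\begin{lem}\label{transferlem}
$\sum_x\int D_x\,dT_x=1$.
\end{lem}

\begin{proof}
Condition on the types. For a free site $a$, let $R(a)$ be $\ind{a>0}$ plus the
conditional mean of the change in $\phi$ when $\eta(a)$ is changed from $0$ to
$1$. The oscillations of $\phi$ are summable, so $R(a)\to0$ as $a\to-\infty$ and
$R(a)\to1$ as $a\to+\infty$.

Let $a<b$ be consecutive free sites, and let $\phi_{ik}$ be the conditional mean
of $\phi$ when $\eta(a)=i$ and $\eta(b)=k$. Then
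\begin{align*}
 R(a)&=\ind{a>0}+\beta(\phi_{11}-\phi_{01})+(1-\beta)(\phi_{10}-\phi_{00}),\\
 R(b)&=\ind{b>0}+\beta(\phi_{11}-\phi_{10})+(1-\beta)(\phi_{01}-\phi_{00}).
\end{align*}
Hence $R(b)-R(a)=\phi_{01}-\phi_{10}+\ind{a\le0<b}$. Telescoping along the
transfer, this is the conditional mean of $\sum_{x=a}^{b-1}D_x(\xi_x)$. Sum over
all consecutive pairs of free sites and average over the types.
\end{proof}

By Lemmas \ref{Dlem} and \ref{transferlem}, for any constant $\gamma$,
\begin{equation}\label{compare}
 N_x\ge\gamma T_x\ \text{ for all }x
 \quad\Longrightarrow\quad E_{\w,\pi}[j_0(\w,\eta_t)]\ge\gamma .
\end{equation}
As a first example, let all sites be free, so that $\pi$ is the Bernoulli$(\beta)$
product measure. Then $N_x=\beta(1-\beta)(p_x-q_x)T_x$, and so
\begin{equation}\label{bernoulli}
 E_{\w,\pi}[j_0(\w,\eta_t)]=\beta(1-\beta)\sum_x(p_x-q_x)\,m_x,
\end{equation}
where $m_x:=\int D_x\,dT_x$ is a probability vector. This is a version of the
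classical relation between the current and a second class particle; see
\cite{FF}.

\begin{proof}[\textbf{Proof of Proposition \ref{key}:}]
Let $r_x:=\alpha f_x/(1+\alpha f_x)$ and $\beta:=\alpha/(\alpha+d)$, so that
$\alpha/(1+\alpha)\le r_x\le\beta$. Independently for each $x$, make $x$ free
with probability $r_x/\beta$ and vacant otherwise. Then $\eta$ has law
$\pi^\w_\alpha$.

Fix $x$, and let $\lambda^-$ and $\lambda^+$ be the laws of $\eta$ on
$(-\infty,x-1]$ and on $[x+2,\infty)$. Put $\lambda:=\lambda^-\otimes\lambda^+$.
By \eqref{frec},
\begin{equation}\label{Nx}
 N_x=\big(p_xr_x(1-r_{x+1})-q_xr_{x+1}(1-r_x)\big)\lambda
 =\alpha(1-r_x)(1-r_{x+1})\,\lambda .
\end{equation}

The parts of $\xi_x$ to the left and to the right of the bond are independent.
If $x$ is free, the left part is the restriction of $\eta$, and has law
$\lambda^-$. If $x$ is vacant, the left part is the restriction of $\eta$ with
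its last free site emptied. Given the types and the other occupation variables,
that site is already empty with probability $1-\beta$. So in this case the law of
the left part is at most $\lambda^-/(1-\beta)$. Altogether, the law of the left
part is at most
\begin{equation}\label{side}
 \left(\frac{r_x}{\beta}+\Big(1-\frac{r_x}{\beta}\Big)\frac1{1-\beta}\right)\lambda^-
 =\frac{1-r_x}{1-\beta}\,\lambda^- .
\end{equation}
The same argument applies to the right part, with $x+1$ in place of $x$. Thus
\[
 T_x\le\frac{(1-r_x)(1-r_{x+1})}{(1-\beta)^2}\,\lambda .
\]
Comparing with \eqref{Nx} gives $N_x\ge\alpha(1-\beta)^2T_x$. Since
$1-\beta=1/(1+\alpha/d)$, the proposition follows from \eqref{compare}.
\end{proof}

With $\alpha=d$, Proposition \ref{key} gives the current $d/4$ at a single
density. To obtain an interval of densities, we use the fact that the bound
\eqref{side} is not attained when another particle is close to the bond. This
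leaves room to insert particles, provided that they are inserted in pairs.

\begin{prop}\label{pairs}
Let $f_x\le1/d$ for all $x$, and let $\e\in(0,1)$. Let $Y\subset\Z$ be a set
whose points are at least $4$ apart, such that
$\max\{f_y,f_{y+1}\}\le(1-\e)/d$ for all $y\in Y$. Let $0\le\delta\le d^2\e/25$.
Sample $\eta$ from $\pi^\w_d$. Then, independently for each $y\in Y$ and with
probability $\delta$, set $\eta(y)=\eta(y+1)=1$. If $\pi$ is the resulting law,
then $E_{\w,\pi}[j_0(\w,\eta_t)]\ge d/4$ for all $t\ge0$.
\end{prop}

\begin{proof}
Assign the types as in the previous proof, with $\alpha=d$ and $\beta=1/2$, and
then change the types of the selected pairs to packed. Since $f\ge1$, we have
$d\le1$ and $d/2\le r_x\le1/2$. For $y\in Y$, both $1-2r_y$ and $1-2r_{y+1}$ are
at least $\e/2$. We will check \eqref{compare} with $\gamma=d/4$.

Suppose first that $x\notin\{y-1,y,y+1\}$ for every $y\in Y$. Then the two sides
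of the bond are independent, the type of $x$ is independent of the sites to its
left, and the type of $x+1$ is independent of the sites to its right. The
description of $\xi_x$ in the previous proof remains valid, because \eqref{pass}
leaves each packed pair in place. So that proof gives $N_x\ge\frac d4T_x$.

Now let $y\in Y$ and $x\in\{y-1,y,y+1\}$. We use the superscripts $0$ and $1$ for
conditioning on the pair $\{y,y+1\}$ being unpacked and packed. Let $\lambda$ be
the law of $\eta$ off $\{x,x+1\}$ given that the pair is unpacked. Define
\[
 G:=\begin{cases}\{\xi(x+2)=1\}&\text{if }x\in\{y-1,y\},\\
 \{\xi(x-1)=1\}&\text{if }x=y+1.\end{cases}
\]

\emph{The unpacked case.} As before,
$N_x^0=d(1-r_x)(1-r_{x+1})\lambda\ge\frac d4T^0_x$. We improve this on $G$. Let
$x\in\{y-1,y\}$. The site $x+2$ is not packed, so $\xi_x(x+2)=0$ whenever $x+1$
is vacant. Hence on $G$, only the first term of the right-hand version of
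\eqref{side} contributes, and $T_x^0\le2(1-r_x)\cdot2r_{x+1}\,\lambda$ there. It
follows that
\begin{equation}\label{gain}
 N^0_x-\frac d4T^0_x\ge d(1-r_x)(1-2r_{x+1})\,\mathbf 1_G\lambda
 \ge\frac{d\e}4\,\mathbf 1_G\lambda .
\end{equation}
For $x=y+1$ the same final bound follows by exchanging left and right.

\emph{The packed case.} By \eqref{pass}, $T^1_x$ is supported on $G$. Under
$T_x^1$, the two sites of $\{y-1,\dots,y+2\}\setminus\{x,x+1\}$ have prescribed
values, and each of these values has $\lambda$-probability at least $d/2$. On
either side of these four sites, $\xi_x$ agrees with $\eta$ except that the
nearest free site may have been emptied, which costs a factor of at most $2$.
Thus $T^1_x\le16d^{-2}\,\mathbf 1_G\lambda$.

The measure $N^1_x$ is nonnegative if $x\in\{y,y+1\}$. If $x=y-1$, then
$\eta(x+2)=1$, so $N^1_x\ge-r_{y+1}^{-1}\mathbf 1_G\lambda\ge-2d^{-1}\mathbf
1_G\lambda$. In all three cases,
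\begin{equation}\label{loss}
 N^1_x-\frac d4T^1_x\ge-\frac6d\,\mathbf 1_G\lambda .
\end{equation}

Since $\delta\le d^2\e/25\le1/25$, we have $(1-\delta)d\e/4\ge6\delta/d$.
Averaging \eqref{gain} and \eqref{loss} with weights $1-\delta$ and $\delta$
gives $N_x\ge\frac d4T_x$.
\end{proof}

\section{The Flux Plateau and the Existence of a Current}\label{sec:plateau}

We now deduce Theorems \ref{plateau} and \ref{criterion}. The space
$\Omega\times\{0,1\}^\Z$ is compact and $(\w,\eta_t)$ is a Feller process on it.
Consequently, weak limits of stationary laws are stationary, and so are limit
points of time averages.

\begin{proof}[\textbf{Proof of Theorem \ref{plateau}:}]
\emph{Lower bound.} The law $P(d\w)\pi^\w_d(d\eta)$ is ergodic and has density
$\rho_*$. So Proposition \ref{key} gives $J(\rho_*)\ge d/4$.

Suppose that \eqref{nondeg} holds. Choose $\e>0$ such that the event
$\max\{f_0,f_1\}\le(1-\e)/d$ has positive probability. Toss an independent fair
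coin at each site. Let $Y$ be the set of $y$ such that
$\max\{f_y,f_{y+1}\}\le(1-\e)/d$ and $y$ is the only site of $[y-3,y+3]$ showing
heads. Construct $\eta$ as in Proposition \ref{pairs}. Then $(\w,\eta)$ is a
factor of $\w$ and an independent i.i.d.\ sequence, so it is ergodic. Its density
is
\[
 \rho_*+\delta\,\E\big[(2-r_0-r_1)\ind{0\in Y}\big],
\]
and the coefficient of $\delta$ is positive. As $\delta$ ranges over
$[0,d^2\e/25]$, these densities fill an interval $[\rho_*,\rho^*]$ with
$\rho^*>\rho_*$. Proposition \ref{pairs} gives $J\ge d/4$ on this interval.

\emph{Upper bound.} Since $J$ is affine across the gaps of $\cR$, it suffices to
consider $\rho\in\cR$. For $P$-a.e.\ $\w$, the conditional law $\nu^\w_\rho$ of
$\eta$ is stationary in the environment $\w$. Its current is a shift-invariant
function of $\w$, and therefore equals $J(\rho)$ almost surely. By Assumption
\ref{slowasm}, for each $n$ we can choose such an environment $\w^n$ with
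$p_x-q_x\le d+1/n$ for $0\le x\le n$.

Average the law $\delta_{\w^n}\otimes\nu_\rho^{\w^n}$ over the shifts by
$0,\dots,n$, and let $\mu$ be a weak limit point as $n\to\infty$. Then $\mu$ is
shift-invariant and stationary, $\int j_0\,d\mu=J(\rho)$, and $p_x-q_x\le d$ for
all $x$, $\mu$-a.s. Decompose the first marginal of $\mu$ into ergodic components
$Q$. The environment does not evolve, so the corresponding components of $\mu$
are stationary. By Proposition \ref{equilibria}, the mean current of such a
component is at most the maximum of the flux $J_Q$ associated with $Q$. But $J_Q$
can be computed from Bernoulli initial conditions, so \eqref{bernoulli} gives
$J_Q(\beta)\le d\beta(1-\beta)\le d/4$. Hence $J(\rho)\le d/4$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{criterion}:}]
Suppose that $1/d:=\sup_xf_x<\infty$, and start the process from $\pi^\w_d$. Any
limit point of the time-averaged laws is stationary, and its current is at least
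$d/4$ by Proposition \ref{key}.

For the converse we use an entropy production argument in the style of
\cite{HS}. Let $\pi$ be stationary with current $j>0$. We claim that for all
$a\in\Z$ and $n\ge1$,
\begin{equation}\label{decay}
 \prod_{x=a}^{a+n-1}\frac{q_x}{p_x}\le e^{2/j-2jn}.
\end{equation}
By \eqref{fdef}, this bounds $f_a$ uniformly in $a$. To prove \eqref{decay} we
may assume that all the $q_x$ in the product are positive.

Let $m$ be the marginal of $\pi$ on the sites $a,\dots,a+n$. Let
$F(\sigma,\sigma')$ be the mean number of transitions per unit time from $\sigma$
to $\sigma'$ in this window. By stationarity, the total flow into each $\sigma$
equals the total flow out of it. In particular, $F(\sigma,\sigma')>0$ implies
$m(\sigma),m(\sigma')>0$, and
\begin{equation}\label{balance}
 \sum_{\sigma,\sigma'}F(\sigma,\sigma')\log\frac{m(\sigma)}{m(\sigma')}=0 .
\end{equation}

A transition caused by one of the two boundary bonds has
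$F(\sigma,\sigma')\le m(\sigma)$, so its term in \eqref{balance} is at least
$-m(\sigma')$. The boundary bonds therefore contribute at least $-2$ in total.

For an interior bond $x$, let $\sigma$ have the values $10$ at $x,x+1$, and let
$\sigma'$ be the result of the jump. Put $A:=p_xm(\sigma)$ and
$B:=q_xm(\sigma')$. Summing over such $\sigma$, we have $\sum(A-B)=j$ and
$\sum(A+B)\le1$. The bond contributes
\[
 \sum(A-B)\log\frac AB-j\log\frac{p_x}{q_x}
 \ge\sum\frac{2(A-B)^2}{A+B}-j\log\frac{p_x}{q_x}
 \ge2j^2-j\log\frac{p_x}{q_x},
\]
where the last step is the Cauchy--Schwarz inequality. Thus \eqref{balance} gives
$2j^2n-j\sum_x\log(p_x/q_x)\le2$, which is \eqref{decay}.
\end{proof}

\section{Stationary Distributions of the Exclusion Process}\label{sec:stat}

It remains to prove Proposition \ref{equilibria}, Theorem \ref{concave} and
Corollary \ref{separation}. We use the following observation twice. Fix an
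interval of length at most $M$. With probability bounded below in terms of $M$
and $c$, the following happens in the next unit of time. The two bonds bordering
the interval do not ring. During the first half of this time, the right clocks
inside the interval ring in an order that moves all particles of any
configuration to the right end of the interval. No other clock inside the
interval rings. We say in this case that the interval is \emph{sorted}.

\subsection{The coupled process}

\begin{lem}\label{order}
Let $(\w,\eta_0,\zeta_0)$ be shift-invariant, and let $\eta_0$ and $\zeta_0$ have
empirical densities $\rho\le\rho'$ almost surely. Then under the basic coupling,
$\P(\eta_t(0)>\zeta_t(0))\to0$. Consequently,
\begin{equation}\label{dbar}
 \E|\eta_t(0)-\zeta_t(0)|\to\rho'-\rho .
\end{equation}
\end{lem}

\begin{proof}
By ergodic decomposition we may assume that the initial law is ergodic. It stays
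ergodic when we adjoin the clocks, which can be obtained by thinning i.i.d.\
Poisson processes. Call $x$ a $+$ discrepancy if $\eta_t(x)>\zeta_t(x)$, and a
$-$ discrepancy if $\eta_t(x)<\zeta_t(x)$. Discrepancies are never created. They
move by nearest-neighbor steps, keep their order, and disappear in pairs of
opposite signs. Their densities $a^\pm(t)$ are the densities of the initial
discrepancies that survive until time $t$. These are nonincreasing in $t$, and
$a^+(t)-a^-(t)=\rho-\rho'\le0$.

Suppose that $a^+(t)\not\to0$. Then discrepancies of both signs survive forever,
with positive densities. So the pairs of consecutive such discrepancies with
signs $+,-$ have a density $\sigma>0$. At any time these pairs span disjoint
intervals, and so those of length more than $M:=\lceil2/\sigma\rceil$ have
density at most $\sigma/2$. Hence for every $t$, with probability at least
$\sigma/2$, the interval $[0,M]$ contains discrepancies of both signs at time
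$t$. If the interval is then sorted, the two configurations become ordered on it,
and a pair of discrepancies must have disappeared. Therefore $a^+(t)-a^+(t+1)$ is
bounded below by a positive constant for all $t$, which is impossible.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{equilibria}:}]
We couple laws in $\cS$ by sampling their configurations independently given
$\w$, and then applying the basic coupling. The empirical density is conserved by
the dynamics. Let $\cR$ be the set of $\rho$ for which $\cS_\rho$ contains a
stationary law. Clearly $0,1\in\cR$. For $\rho\in\cR$, both the uniqueness of
$\nu_\rho$ and the convergence $\mu_t\to\nu_\rho$ follow from \eqref{dbar} with
$\rho'=\rho$.

Conditioning a stationary law in $\cS$ on its empirical density gives stationary
shift-invariant laws. Their first marginals equal $P$, because $P$ is ergodic. So
every stationary law in $\cS$ is a mixture of the $\nu_\rho$.

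Let $\rho_n\in\cR$ converge to $\rho$, and let $\nu$ be a limit point of
$\nu_{\rho_n}$. Taking limits in \eqref{dbar}, we obtain a shift-invariant
coupling of $\nu_{\rho_n}$ and $\nu$ which disagrees at the origin with
probability $|\rho_n-\rho|$. Hence $\nu\in\cS_\rho$, and $\cR$ is closed.

Finally, let $\mu\in\cS_\rho$ with $\rho\notin\cR$, and let $\nu$ be a limit
point of $\mu_t$. Applying \eqref{dbar} to $\mu$ and $\mu_s$ shows that $\nu$ is
invariant under the evolution for time $s$, so $\nu$ is stationary. By Lemma
\ref{order}, $\nu$ can be coupled to lie above $\nu_{\rho_1}$ and below
$\nu_{\rho_2}$. Its empirical density thus lies in $[\rho_1,\rho_2]$, and so
$\nu$ is a mixture of $\nu_{\rho_1}$ and $\nu_{\rho_2}$. The weights are
determined by the mean density $\rho$, which gives \eqref{mixture}.
\end{proof}

We note that \eqref{dbar} also gives $|J(\rho)-J(\rho')|\le2|\rho-\rho'|$.

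\subsection{Second class particles of two colors}

Theorem \ref{concave} will follow from the next proposition. Its proof views the
second class particles as the sites of a second exclusion process, an idea that
comes from the work on microscopic concavity in \cite{BKS}. To that process we
apply G\"artner's exponential transform \cite{Gar}, which here gives an
inequality rather than an equation.

\begin{prop}\label{strict}
Let Assumptions \ref{ergasm} and \ref{driftasm} hold. Let $\rho_1<\rho<\rho_2$
belong to $\cR$, and write $\rho=(1-\vartheta)\rho_1+\vartheta\rho_2$. Then
\[
 \Gamma:=J(\rho)-(1-\vartheta)J(\rho_1)-\vartheta J(\rho_2)>0 .
\]
\end{prop}

Run the basic coupling of $\nu_{\rho_1}$, $\nu_\rho$ and $\nu_{\rho_2}$, and take
a limit point of the time averages. By Lemma \ref{order}, this gives a
shift-invariant and stationary coupled process $\zeta_t\le\eta_t\le\zeta'_t$ with
these three marginals. A site $x$ with $\zeta_t(x)<\zeta'_t(x)$ holds a
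\emph{second class particle}, whose \emph{color} is $\eta_t(x)$. Second class
particles keep their order. Their sequence of colors changes only when a clock
rings between two adjacent ones. At the bond $x$, the colors $10$ become $01$ at
rate $p_x$, and $01$ become $10$ at rate $q_x$.

Let $A$ be the event that there is a second class particle at the origin at time
$0$. On $A$, let $X_i(t)$, $i\in\Z$, be the positions of the second class
particles in increasing order, with $X_0(0)=0$. Let $K_t$ be the net number of
exchanges $10\to01$ between the labels $0$ and $1$ by time $t$.

\begin{lem}\label{swaplem}
$\E[K_t;A]=(\rho_2-\rho_1)\Gamma t$.
\end{lem}

\begin{proof}
Attribute each exchange to the initial position of the left particle involved. By
shift invariance, $\E[K_t;A]$ is the mean net number of exchanges at the bond $0$
by time $t$. By stationarity, it equals $\kappa t$ for a constant $\kappa$, which
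we now identify.

Normalize the three height functions to vanish at the bond $0$ at time $0$, and
put $W_t:=h^\eta_t-(1-\vartheta)h^\zeta_t-\vartheta h^{\zeta'}_t$. Then
$\E W_t(0)=\Gamma t$. On $A$, the bond $X_0(t)$ separates the labels $0$ and $1$.
At this bond, $h^{\zeta'}_t-h^\zeta_t=0$ and $h^\eta_t-h^\zeta_t=K_t$. Hence
$K_t=W_t(X_0(t))$.

The spatial increments of $W_t$ form a bounded stationary sequence with empirical
mean zero, whose law does not depend on $t$. So
$\E\max_{|x|\le5t}|W_t(x)-W_t(0)|=o(t)$. Also $|X_0(t)|$ is dominated by a
Poisson variable of mean $4t$. It follows that
\[
 \kappa t=\E[W_t(0);A]+o(t).
\]

Let $A_x$ be the event $A$ shifted to the site $x$. Since
$|W_t(x)-W_0(x)-W_t(0)|\le2|x|$, shift invariance gives
$\E[W_t(0);A]=\E[W_t(0);A_x]+O(|x|)$. Average this over $0\le x\le\sqrt t$. The
average of the $\mathbf 1_{A_x}$ tends to $\rho_2-\rho_1$ in $L^2$, and
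$\|W_t(0)\|_2=O(t)$. Thus $\kappa t=(\rho_2-\rho_1)\Gamma t+o(t)$.
\end{proof}

\begin{lem}\label{meetlem}
Almost surely on $A$, for every $i$, the set
$\{s\ge0:X_{i+1}(s)=X_i(s)+1\}$ has infinite Lebesgue measure.
\end{lem}

\begin{proof}
By shift invariance it suffices to treat $i=0$. Shift invariance also shows that
$\P(X_1(n)-X_0(n)>M;A)$ is the probability that at time $n$ there is a second
class particle at $0$ and none in $[1,M]$. This probability does not depend on
$n$, and it tends to $0$ as $M\to\infty$. By Fatou's lemma,
$\liminf_n(X_1(n)-X_0(n))<\infty$ almost surely on $A$. If the interval
$[X_0(n),X_1(n)]$ is sorted during $[n,n+1]$, then its two second class particles
are adjacent during $[n+\frac12,n+1]$. The conditional Borel--Cantelli lemma
finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{strict}:}]
Choose $\tau\in(0,1)$ with $q_x\le\tau p_x$ for all $x$. Construct the coupled
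process from two independent copies of the clocks. At each bond, use the second
copy while both endpoints hold second class particles, and the first copy at all
other times. Let $\cG$ be generated by $\w$, the initial configurations and the
first copy. The paths of $\zeta$ and $\zeta'$ are $\cG$-measurable. Given $\cG$
and on $A$, the colors form an exclusion process on the labels. Between the
labels $i$ and $i+1$, its right rate at time $s$ is
\[
 \hat p_i(s):=p_{X_i(s)}\ind{X_{i+1}(s)=X_i(s)+1},
\]
and its left rate is at most $\tau\hat p_i(s)$.

Let $H_s$ be the height function of this process with $H_0(0)=0$, so that
$H_t(0)=K_t$. Put $Z_s(i):=\E[\tau^{H_s(i)}\mid\cG]$. We claim that
\begin{equation}\label{gartner}
 \partial_sZ_s(i)\le\hat p_i(s)\big(Z_s(i-1)+\tau Z_s(i+1)-(1+\tau)Z_s(i)\big).
\end{equation}
To see this, evaluate the bracket with $\tau^{H}$ in place of $Z$, and compare it
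with the drift of $\tau^{H(i)}$. There are three cases for the colors of $i$ and
$i+1$.
\begin{itemize}
\item If the colors are equal, the bracket and the drift both vanish.
\item If they are $10$, the bracket is $(\tau-1)\tau^{H(i)}$, and the drift is
 $\hat p_i$ times this.
\item If they are $01$, the bracket is $(1-\tau)\tau^{H(i)}$, and the drift is at
 most $\tau\hat p_i(\tau^{-1}-1)\tau^{H(i)}$, which is $\hat p_i$ times the
 bracket.
\end{itemize}

Given $\cG$, let $(V_s)_{s\le t}$ be the walk on the labels which starts at $0$,
and which at time $s$ jumps from $i$ to $i-1$ at rate $\hat p_i(t-s)$ and to
$i+1$ at rate $\tau\hat p_i(t-s)$. We write $\mathbf P$ and $\mathbf E$ for its
law and expectation. The rates are bounded and $Z_s(i)$ grows at most
exponentially in $i$. So \eqref{gartner} implies that $\mathbf E\,Z_{t-s}(V_s)$
is nondecreasing in $s$, and
\[
 Z_t(0)\le\mathbf E\,\tau^{H_0(V_t)} .
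\]

For $i\le0$, $H_0(i)$ is the number of labels of color $1$ in $(i,0]$. For $i>0$,
$H_0(i)+i$ is the number of labels of color $0$ in $(0,i]$. Both colors have
positive density, so
\[
 \tau^{H_0(i)}\le g(i)(1+\tau^{-i})
\]
for a function $g\le1$ with $g(i)\to0$ as $|i|\to\infty$. The process
$\tau^{-V_s}$ is a martingale. Tilting by it turns $V$ into the walk $V'$ whose
left and right rates are exchanged. Therefore
\begin{equation}\label{twowalks}
 Z_t(0)\le\mathbf E\,g(V_t)+\mathbf E\,g(V'_t)\le2 .
\end{equation}

We next show that $|V_t|\to\infty$ in probability as $t\to\infty$. The jump chain
of $V$ is a biased, hence transient, simple random walk. So it suffices to show
that the number of jumps tends to infinity in probability. Fix $k$. By Lemma
\ref{meetlem}, there are $k$ disjoint bounded time intervals over each of which
$\int\hat p_i(s)\,ds\ge k$ for all $|i|\le k$. Let $t$ lie beyond all of them. If
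$V$ makes fewer than $k$ jumps, then it stays in $[-k,k]$ and makes no jump
during one of the corresponding reversed intervals. This has $\mathbf
P$-probability at most $ke^{-k}$, which proves the claim. The same argument
applies to $V'$.

Thus \eqref{twowalks} gives $Z_t(0)\to0$ almost surely on $A$. By Jensen's
inequality,
\[
 \E[K_t\mid\cG]\ge\frac{\log(1/Z_t(0))}{\log(1/\tau)} .
\]
The right side is bounded below by a constant and tends to infinity. By Fatou's
lemma $\E[K_t;A]\to\infty$, and Lemma \ref{swaplem} gives $\Gamma>0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{concave}:}]
By Proposition \ref{strict}, the restriction of $J$ to $\cR$ is concave. Since
$J$ is its linear interpolation across the gaps, $J$ is concave. If
$\rho\notin\cR$, then $J$ is affine near $\rho$. Conversely, suppose that $J$ is
affine near $\rho\in(0,1)$. Let $[\rho_1,\rho_2]$ be the maximal interval around
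$\rho$ on which it is affine. Its endpoints belong to $\cR$, and so Proposition
\ref{strict} shows that $\rho\notin\cR$.

It remains to compute $J'(0+)$. Concavity and $J(0)=J(1)=0$ give $J\ge0$. Let
$\rho\in\cR$ and $n_x:=\int\eta(x)\,d\nu^\w_\rho$. For $P$-a.e.\ $\w$,
\[
 J(\rho)=p_xn_x-q_xn_{x+1}-(p_x-q_x)\int\eta(x)\eta(x+1)\,d\nu^\w_\rho
 \le p_xn_x-q_xn_{x+1}.
\]
Iterating this gives $n_0\ge J(\rho)f$. After averaging over $\w$ and
interpolating across the gaps, we obtain
\begin{equation}\label{linear}
 J(\rho)\le v\rho,\qquad\rho\in[0,1].
\end{equation}

In the other direction, $f\le1/d_0$ with $d_0:=\essinf(p_0-q_0)$. The law
$P(d\w)\pi^\w_\alpha(d\eta)$ has a density $\rho(\alpha)\in(0,\alpha/v]$. By
Proposition \ref{key}, for $\alpha\le d_0$,
\[
 \frac{J(\rho(\alpha))}{\rho(\alpha)}\ge\frac v{(1+\alpha/d_0)^2}.
\]
Letting $\alpha\to0$ gives $J'(0+)=v$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{separation}:}]
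By Theorem \ref{plateau} and concavity, $\{J=d/4\}$ is an interval
$[\rho_-,\rho_+]$ with $\rho_-\le\rho_*<\rho_+$. We have $\rho_+<1$ because
$J(1)=0$, and $\rho_-\ge d/(4v)$ by \eqref{linear}. By Theorem \ref{concave},
$\cR\cap[\rho_-,\rho_+]=\{\rho_-,\rho_+\}$. The statements about stationary laws
and convergence now follow from Proposition \ref{equilibria}.

Condition \eqref{nondeg} gives $\rho_*<1/2$, and so $\rho_-<1/2$. Suppose that
$p_0-q_0\ge d$ almost surely. Then $P(p_0-q_0>d)>0$, since otherwise $f=1/d$
almost surely. The process $1-\eta_t(-x)$ is the exclusion process in the
environment $\tilde\w:=(p_{-x-1},q_{-x-1})_{x\in\Z}$, whose flux is therefore
$J(1-\rho)$. This environment satisfies Assumptions \ref{ergasm} and
\ref{slowasm} with the same $d$, and $f(\tilde\w)<1/d$ with positive probability.
Theorem \ref{plateau} applied to $\tilde\w$ gives
\[
 1-\rho_+\le E_P\left[\frac{d\,f(\tilde\w)}{1+d\,f(\tilde\w)}\right]<\frac12 .
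 \qedhere
\]
\end{proof}

\end{document}
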